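# The Arakelov equality alone characterizes totally geodesic families of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of abelian varieties with proper, generically finite period map is totally geodesic if and only if every irreducible non-unitary summand of its variation of Hodge structure satisfies the Arakelov equality. The base is a smooth quasi-projective variety of any dimension. No positivity, stability or length condition is assumed. Totally geodesic ball quotients are characterized by a single numerical equality. We also prove a sharp Arakelov inequality and a uniformization theorem in every weight.

## 1. Introduction

### 1.1 Setting

Let $U$ be a smooth connected complex quasi-projective variety of dimension $n\ge1$. Let $Y$ be any smooth projective compactification with simple normal crossing (snc) boundary $D$, and put $L=K_Y+D$. Let $\mathbb H$ be a polarized integral variation of Hodge structure on $U$. We assume throughout:

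- the monodromy lies in a torsion-free group $\Gamma$ of automorphisms of the polarized lattice, and the local monodromies along $D$ are unipotent;
- the period map $\varphi:U\to\Gamma\backslash\mathcal D$ is proper and generically finite.

The *abelian case* is $\mathbb H=R^1f_*\mathbb Z$ for a family $f$ of principally polarized abelian varieties, with $\Gamma\backslash\mathcal D=\mathcal A_g$ a fine moduli space. It includes the setting of Costantini–Greb–Tamborini [CGT], whose non-extendability condition implies properness.

The divisor $L$ is big [Zuo]. For a divisor class $N$ on $Y$ put
$$\deg N=\frac1n\,\frac{d}{dt}\Big|_{t=0}\operatorname{vol}(L+tN),$$
and let $\mu=\deg/\operatorname{rk}$ be the associated slope. Thus $\mu(\Omega^1_Y(\log D))=\operatorname{vol}(L)/n$. If $L$ is nef, then $\deg N=N\cdot L^{n-1}$. In the situation of [CGT], this is the degree computed on their birational model (see §2.1).

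Let $U\xrightarrow{b}S\xrightarrow{\nu}\Gamma\backslash\mathcal D$ be the Stein factorization of $\varphi$. So $S$ is normal, $b$ is a proper modification, and $\nu$ is finite. We call $S$ *locally symmetric* if it is smooth and its universal cover is a bounded symmetric domain. If that domain is the ball, $S$ is a *ball quotient*.

In the abelian case we call $f$ *totally geodesic* if $S$ is smooth and $\nu$ is a totally geodesic immersion. Then $\varphi(U)$ is a totally geodesic subvariety. If moreover $L$ is nef, then $U=S$ by the negativity lemma. The condition has to be placed on $\nu$, because a ramified cover of a compact Shimura variety has totally geodesic image but fails the Arakelov equalities.

A *summand* is a complex subvariation $\mathbb V\subset\mathbb H_{\mathbb C}$. Let $(E=\bigoplus E^p,\theta)$ be its logarithmic Higgs bundle on $Y$. We call $\mathbb V$ *non-unitary* if $\theta\ne0$.

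In the abelian case put $h=\operatorname{rk}E^{1,0}$ and $h'=\operatorname{rk}E^{0,1}$. Let $\zeta(\mathbb V)$ be the maximal rank of $\theta_v:E^{1,0}\to E^{0,1}$ for $v\in T_U$. This is the *length* of [MVZ] and [CGT]: the $k$-th iterated Higgs field on $\det E^{1,0}$, evaluated at $v^k$, is $k!\wedge^k\theta_v$. The *Arakelov equality* and the *length equality* are
$$\mu(E^{1,0})-\mu(E^{0,1})=\mu(\Omega^1_Y(\log D)),\tag{A}$$
$$\zeta(\mathbb V)=\frac{hh'(n+1)}{(h+h')\,n}.\tag{L}$$

### 1.2 Previous results

Over curves, Viehweg and Zuo [VZ04] characterized totally geodesic families by (A). In higher dimension they proved the inequality $\le$ in (A), assuming that $\Omega^1_Y(\log D)$ is nef and $L$ is ample with respect to $U$ [VZ07].

Under the same assumptions, Möller, Viehweg and Zuo [MVZ] characterized totally geodesic families (Kuga fibre spaces) by (A) together with length equalities. They left open whether the length equalities are needed. Problems in the non-compact case of their proof are pointed out in [CGT, Remark 1.3 and §5.7].

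The strongest result I know without positivity assumptions is [CGT, Theorem 1.2]. It requires $U$ to be projective or a surface. It characterizes totally geodesic ball quotients by three conditions: stability of all symmetric powers of the logarithmic cotangent sheaf on a suitable model, and (A) and (L) for all irreducible non-unitary summands.

### 1.3 New results

**Theorem A.** *In the abelian case, every non-unitary summand satisfies $\mu(E^{1,0})-\mu(E^{0,1})\le\mu(\Omega^1_Y(\log D))$. The family is totally geodesic if and only if every irreducible non-unitary summand satisfies* (A).

**Theorem B.** *In the abelian case, every summand satisfies*
$$\deg E^{1,0}\le\frac{\zeta(\mathbb V)}{n+1}\operatorname{vol}(L).\tag{B}$$
*If equality holds for one non-unitary summand, then $S$ is a ball quotient. Moreover, the following are equivalent.*

1. *The family is totally geodesic and $S$ is a ball quotient.*
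2. *Equality holds in* (B) *for $\mathbb V=R^1f_*\mathbb C$.*
3. *Every irreducible non-unitary summand satisfies* (A) *and* (L).

For a summand of arbitrary weight put
$$\lambda(\mathbb V)=\sum_p p\,c_1(E^p),\qquad \sigma(\mathbb V)=\sum_p(p-\bar p)^2\operatorname{rk}E^p,\qquad \bar p=\frac{\sum_p p\operatorname{rk}E^p}{\operatorname{rk}E}.$$

**Theorem C.** *Let $\mathbb H$ have any weight.*

1. *Every summand satisfies $n\deg\lambda(\mathbb V)\le\sigma(\mathbb V)\operatorname{vol}(L)$.*
2. *Suppose equality holds for finitely many non-unitary summands whose Higgs fields $T_U\to\operatorname{End}E$ have no common kernel at a general point. Then $S$ is locally symmetric, and these Higgs fields are parallel for the Bergman metric of $S$ and the Hodge metric.*
3. *Conversely, if $S$ is locally symmetric, equality holds for every irreducible summand with parallel Higgs field.*

Theorem B extends the characterization of [CGT] to quasi-projective bases of all dimensions and removes its stability hypothesis. Since (A) and (L) give equality in (B), it also yields the uniformization from a single summand that is left unresolved in [CGT, §5.7].

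Theorem A removes the length conditions as well and covers all bounded symmetric domains. It settles the question of [MVZ]. To my knowledge it is new even for projective $U$ with ample canonical bundle.

### 1.4 Method

We apply the Chern–Lu form of the Bochner formula to $\theta$, using approximate Kähler–Einstein metrics. Such metrics were used by Enoki [En] and Guenancia [Gu] to prove semistability of tangent sheaves.

The linear algebra behind (B) is Royden's averaging argument [Roy]. For related Milnor–Wood inequalities over compact bases see [KM], [Sp], [CG]. Curvature methods for Arakelov inequalities appear in [Ey], and sharp inequalities of any weight over compact curves appear in [BCGT].

The main difficulty is the equality case. We assume neither a minimal model of $(Y,D)$ nor regularity or completeness of a limiting metric. We pass to the limit only in the volume forms, and we obtain completeness at the end from properness of $\varphi$.

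## 2. Preliminaries

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and identify a Hermitian matrix $(g_{k\bar l})$ with the form $\frac{i}{2\pi}\sum g_{k\bar l}\,dz_k\wedge d\bar z_l$. Thus $\operatorname{Ric}\omega=-dd^c\log\omega^n$ and $\Delta=\operatorname{tr}_\omega dd^c$. The letter $C$ denotes varying positive constants.

### 2.1 Volumes

The volume is homogeneous of degree $n$, birationally invariant, and nondecreasing in effective directions. By [BFJ, Theorem A] it is $C^1$ on the big cone. At a nef and big class $P$, its derivative in the direction $N$ is $nP^{n-1}\cdot N$.

**Lemma 1.** *Let $p:W\to Y$ be a birational morphism with $W$ smooth and projective. Suppose $p^*L\equiv P+R$, where $P$ is nef, $R$ is an effective $\mathbb R$-divisor, and $P^n\ge\operatorname{vol}(L)$. Then*
$$P^n=\operatorname{vol}(L),\qquad \deg N=p^*N\cdot P^{n-1}\ \text{ for all }N,\qquad R\cdot P^{n-1}=0.$$

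*Proof.* The function $t\mapsto\operatorname{vol}(L+tN)-\operatorname{vol}(P+tp^*N)$ is nonnegative, and it is $\le0$ at $t=0$. So it vanishes at $0$ together with its derivative. This gives the first two claims. Taking $N=L$ gives the third. ∎

For the model $(Y_c,D_c)$ of [CGT], take a common resolution and let $P$ be the pullback of $K_{Y_c}+D_c$. Then $R$ is effective and exceptional over $Y_c$, so the lemma applies. Hence our degrees agree with theirs.

### 2.2 Forms of Poincaré growth

Let $(W,D_W)$ be a projective snc pair. Let $s_i$ be sections defining the components of $D_W$, with small Hermitian norms, and put
$$\ell=\sum_i\log\big((\log|s_i|^2)^2\big)\ge0.$$
If $\omega_A$ is a Kähler form on $W$ and the norms are small enough, then $\omega_A-dd^c\ell$ is the Carlson–Griffiths Kähler metric on $W\setminus D_W$. A metric uniformly equivalent to it is *of Poincaré type*. Such a metric is complete of finite volume, $\ell$ is integrable, and $d\ell$ and $dd^c\ell$ are bounded.

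Call a $(1,1)$-form $\xi$ on $W\setminus D_W$ *tame of class $[\alpha]$* if it is bounded for these metrics and
$$\xi=\alpha+dd^cw,\qquad |w|\le C(1+\ell),$$
with $\alpha$ smooth and closed on $W$ and $w$ smooth on $W\setminus D_W$.

Let $s$ be a section of a Hermitian line bundle, of small norm and with zeros in $D_W$. Put $x=-\log|s|^2$. Locally $s$ is a unit times a monomial, so the identity
$$-dd^c\log x=x^{-2}dx\wedge d^cx-x^{-1}dd^cx\tag{2.1}$$
shows that $dd^c\log x$ is tame of class $0$. It follows that tameness is preserved by pullback along morphisms of snc pairs that map the open part into the open part.

**Lemma 2.** (a) *The integral of a product of $\dim W$ tame forms is the intersection number of their classes.*

(b) *Let $\omega$ be a Kähler metric of Poincaré type and $w$ a bounded smooth function. If $\Delta w\ge Q$ with $Q$ measurable and bounded below, then $\int Q\,\omega^{\dim W}\le0$.*

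*Proof.* There are compactly supported cutoffs $\chi_k=\chi(\ell/k)$ increasing to $1$, with $|dd^c\chi_k|\le C/k$. If $w$ is smooth and integrable and $T$ is closed and bounded, then
$$\int\chi_k\,dd^cw\wedge T=\int w\,dd^c\chi_k\wedge T\longrightarrow0.$$
This gives (b) by monotone convergence. For (a), it lets us replace the tame forms by their smooth representatives one at a time. ∎

### 2.3 Hodge forms

Let $\nabla$ be the Chern connection of the Hodge metric on $E|_U$. The flat connection is $\nabla+\theta+\theta^*$, and the curvature of $\nabla$ is
$$\Theta^E(v,\bar w)=[\theta_w^*,\theta_v].$$
Let $H$ act on $E^p$ by $p-\bar p$. Then $\operatorname{tr}H=0$, $|H|^2=\sigma(\mathbb V)$ and $[H,\theta_v]=-\theta_v$. Hence
$$\eta_{\mathbb V}(v,\bar w):=\operatorname{tr}(\theta_v\theta_w^*)=\operatorname{tr}\big(H\,[\theta_w^*,\theta_v]\big).\tag{2.2}$$

So $\eta_{\mathbb V}\ge0$ is the Chern form of $\bigotimes(\det E^p)^{\otimes p}$. It is tame of class $\lambda(\mathbb V)$. Indeed, it is bounded by the Schwarz lemma for period maps [GS]. The Hodge norm of a local generator of $\det E^p$ and its inverse grow at most like powers of logarithms ([CKS, Theorem 5.21], [Kol, §5]).

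The form $\eta_{\mathbb H}$ is the pullback under $\varphi$ of a complete Hermitian metric on $\Gamma\backslash\mathcal D$.

The variation $\mathbb H$ is pulled back from $S$. So is every summand, because $\pi_1(U)\to\pi_1(S)$ is surjective. Finally, $\mathbb H_{\mathbb C}$ is an orthogonal sum of irreducible summands.

### 2.4 Symmetric domains

For a bounded symmetric domain $X$, let $\omega_X$ be the Bergman metric, normalized by $\operatorname{Ric}\omega_X=-\omega_X$. We use the same notation for smooth quotients of $X$. Every invariant Kähler metric on $X$ has the same Levi-Civita connection as $\omega_X$, and a proportional volume form.

**Lemma 3.** *Let $\dim X=n$. Let $\Phi:\widetilde U\to X$ be holomorphic, generically of rank $n$, and equivariant for a homomorphism $\pi_1(U)\to\operatorname{Aut}X$. Regard $\xi=\Phi^*\omega_X$ as a form on $U$. Then $L\equiv P+R$, where $P$ is nef, $\xi$ is tame of class $P$, and $R$ is an effective $\mathbb R$-divisor whose restriction to $U$ is the ramification divisor of $\Phi$.*

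*Proof.* By the Schwarz lemma, $\xi\le C(\omega_Y-dd^c\ell)$ for a Kähler form $\omega_Y$ on $Y$. In a local frame of $L$, the density of $\xi^n$ is therefore bounded, and its logarithm is plurisubharmonic on $U$. So $\xi^n$ defines a singular metric on $L$ whose curvature current $T$ is positive on $Y$.

On $U$, the current $T$ is the sum of $\xi$ and the ramification divisor. Siu's decomposition gives $T=\bar\xi+[R]$, where $\bar\xi$ is the extension of $\xi$ by zero. The divisor $R$ has finitely many components, because those meeting $U$ have coefficient at least $1$.

Put $P=L-R$. Write $\bar\xi=\alpha+dd^cw$ with $\alpha$ smooth of class $P$ and $w$ quasi-plurisubharmonic. Since $C(\omega_Y-dd^c\ell)-\bar\xi\ge0$ as currents on $Y$, the function $-C\ell-w$ is also quasi-plurisubharmonic. Both functions are bounded above, so $|w|\le C(1+\ell)$.

Thus $\xi$ is tame and $\bar\xi$ has zero Lelong numbers. A class containing a closed positive current with zero Lelong numbers is nef [Dem]. ∎

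## 3. Approximate Kähler–Einstein metrics

**Proposition 4.** *There are birational morphisms $p_j:W_j\to Y$, with $W_j$ smooth projective and $p_j^{-1}(D)$ snc, Kähler metrics $\omega_j$ of Poincaré type on $U_j=p_j^{-1}(U)$, and continuous forms $0\le\Psi_j\le\omega_j^n$, such that:*

1. *$\omega_j$ is tame of a class $A_j$, with $A_j^n\to\operatorname{vol}(L)$ and $p_j^*N\cdot A_j^{n-1}\to\deg N$ for all $N$;*
2. *$\operatorname{Ric}\omega_j\ge-(1+r_j)\omega_j$ for bounded functions $r_j\ge0$ with $\int r_j\,\omega_j^n\to0$;*
3. *$\int(\omega_j^n-\Psi_j)\to0$, and $dd^c\log\Psi_j=\omega_j+[B_j]$ on $U_j$ for an effective $\mathbb Q$-divisor $B_j$.*

*Proof.* **Step 1: the classes.** For small rational $\varepsilon>0$, the pair $(Y,(1-\varepsilon)D)$ is klt and $L_\varepsilon=L-\varepsilon D$ is big. By [BCHM] it has a log canonical model $Y\dashrightarrow Y_\varepsilon$, and this map extracts no divisor.

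Choose a common resolution $p:W\to Y$, $q:W\to Y_\varepsilon$ with $D_W=p^{-1}(D)_{\rm red}$ snc. Then
$$p^*L_\varepsilon\equiv P_\varepsilon+F,\qquad K_W+D_W=p^*L+G.$$
Here $P_\varepsilon$ is the pullback of an ample class on $Y_\varepsilon$, and $P_\varepsilon^n=\operatorname{vol}(L_\varepsilon)$. The divisor $F\ge0$ is $q$-exceptional. The divisor $G\ge0$ is $p$-exceptional, hence also $q$-exceptional.

By Kodaira's lemma there is $F'\ge0$ such that $A=P_\varepsilon-\delta F'$ is ample for all small rational $\delta>0$. Then
$$K_W+D_W\equiv A+B,\qquad B=F+G+\varepsilon p^*D+\delta F'\ge0.$$
As $\delta\to0$, we have $B\cdot A^{n-1}\to\varepsilon\,p^*D\cdot P_\varepsilon^{n-1}$. By Lemma 1, applied to $L_\varepsilon$, and the $C^1$ property of the volume, $p^*N\cdot P_\varepsilon^{n-1}\to\deg N$ as $\varepsilon\to0$.

We can therefore choose $(W_j,A_j,B_j)$ with the limits in (1) and with $B_j\cdot A_j^{n-1}\to0$. Fix one of them and drop the index. In Steps 2–4, constants may depend on it but not on the parameter $t$.

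**Step 2: the equation.** Choose a Kähler form $\omega_A$ of class $A$ and a smooth volume form $dV$ of mass $1$ on $W$. Put
$$\omega_0=\omega_A-dd^c\ell,\qquad \Omega=\frac{\exp(-\ell)\,dV}{\prod|s_i|^2}.$$
On $W\setminus D_W$ we have $dd^c\log\Omega=\omega_0+\beta$, where $\beta$ is a smooth form on $W$ of class $B$.

Let $s$ be the section defining an integral multiple $mB$. Give $\mathcal O(mB)$ a metric of curvature $m\beta$, scaled so that $|s|$ is small. For $0<t\le1$ put
$$\psi=\tfrac1m\log|s|^2,\qquad\psi_t=\tfrac1m\log(|s|^2+t).$$

Since $\psi_t$ is smooth on $W$, the theorem of Kobayashi and Tian–Yau applies ([Kob], [TY]; see also [BG, §4]). For $D=\emptyset$ it is the Aubin–Yau theorem. It gives a bounded smooth function $u_t$ on $W\setminus D_W$ such that $\omega_t=\omega_0+dd^cu_t$ is of Poincaré type and
$$\omega_t^n=\exp(u_t+\psi_t)\,\Omega.$$
In particular $\omega_t$ is tame of class $A$. We claim that
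$$-C\le u_t\le\ell+C.\tag{3.1}$$

The lower bound follows from the Omori–Yau maximum principle, because $\psi_t$ and $\log(\Omega/\omega_0^n)$ are bounded above uniformly in $t$.

For the upper bound, note that $u_t-\ell$ extends to an $\omega_A$-plurisubharmonic function on $W$, and
$$\int\exp(u_t-\ell+\psi)\,dV\le\int\omega_t^n=A^n.$$
Jensen's inequality bounds the mean of $u_t-\ell$ from above. The supremum of an $\omega_A$-plurisubharmonic function exceeds its mean by at most a fixed constant. This proves (3.1).

**Step 3: no mass escapes to $Z=D_W\cup\operatorname{Supp}B$.** Put
$$\ell'=2\ell+\log\big((\log|s|^2)^2\big),\qquad\omega'=\omega_A-dd^c\ell'.$$
The function $\ell'$ is an exhaustion of $W\setminus Z$. By (2.1), $\omega'$ is a Kähler form there if the norms were chosen small enough, and its pullback to a log resolution of $Z$ is tame of class $A$.

We have $\omega_t=\omega'+dd^cw_t$ with $w_t=u_t-\ell+\ell'$. By (3.1),
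$$\tfrac12\ell'-C\le w_t\le\ell'+C.$$
For $a\in\{0,1\}$ write $\omega_A^a\wedge(\omega_t^{n-a}-\omega'^{\,n-a})=dd^cw_t\wedge T$, with $T$ a closed positive form. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. By Stokes' theorem,
$$\int\chi(w_t-k)\,dd^cw_t\wedge T=-\int\chi'(w_t-k)\,dw_t\wedge d^cw_t\wedge T\ge0.$$
Hence
$$\int_{\{\ell'\le2(k+1+C)\}}\omega_A^a\wedge\omega_t^{n-a}\ \ge\ \int_{\{\ell'\le k-C\}}\omega_A^a\wedge\omega'^{\,n-a}.$$
The right side is independent of $t$. By Lemma 2 it tends to $A^n$ as $k\to\infty$, and $A^n$ is the total mass of $\omega_A^a\wedge\omega_t^{n-a}$.

Consequently, if $0\le f_t\le1$ and $f_t\to0$ locally uniformly on $W\setminus Z$ as $t\to0$, then
$$\int f_t\,\omega_A^a\wedge\omega_t^{n-a}\longrightarrow0.\tag{3.2}$$

**Step 4: conclusion.** We have $\operatorname{Ric}\omega_t=-\omega_t-\beta_t$, where $\beta_t=\beta+dd^c\psi_t$. Put $\tau_t=t/(|s|^2+t)$. Convexity of $x\mapsto\log(\exp x+t)$ gives $\beta_t\ge\tau_t\beta\ge-C\tau_t\omega_A$.

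Let $\gamma_t=\beta_t+C\tau_t\omega_A\ge0$ and $r_t=\operatorname{tr}_{\omega_t}\gamma_t$. Then $r_t$ is bounded and $\beta_t\le\gamma_t\le r_t\omega_t$. By Lemma 2 and (3.2),
$$\int r_t\,\omega_t^n=n\int\gamma_t\wedge\omega_t^{n-1}\longrightarrow n\,B\cdot A^{n-1}.$$

Finally put $\Psi_t=\exp(\psi-\psi_t)\,\omega_t^n=\exp(u_t+\psi)\Omega$. Then $dd^c\log\Psi_t=\omega_t+[B]$, and $\int(\omega_t^n-\Psi_t)\to0$ by (3.2). Choosing $t$ small enough for each $j$ finishes the proof. ∎

The next lemma is the Ahlfors–Schwarz lemma for the forms $\Psi_j$.

**Lemma 5.** *Let $O\subset U_j$ be open, and let $\pi:O\to Z$ be a proper modification of a manifold $Z$ whose universal cover is a bounded symmetric domain $X$. Then $\Psi_j\le\pi^*\omega_Z^n$ on $O$.*

*Proof.* After base change we may assume $Z=X\subset\mathbb C^n$, in its convex Harish-Chandra realization. Write $\Psi_j=g\,\pi^*\omega_{\rm euc}^n$.

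Outside an analytic subset of codimension at least two in $X$, the function $\log g$ is plurisubharmonic. So $g$ is locally bounded. On $O$, the function $g$ is locally a smooth positive function times a product of rational powers of absolute values of holomorphic functions. Boundedness forces the corresponding divisor to be effective. Thus $g$ is continuous on $O$, and where it is positive it is smooth with $dd^c\log g=\omega_j$.

Let $0<c<1$. The Bergman volume form of $cX$ tends to infinity at the boundary. So $\Psi_j/\pi^*\omega_{cX}^n$ attains a positive maximum on $\pi^{-1}(cX)$. At a maximum point $\omega_j\le\pi^*\omega_{cX}$, and hence $\Psi_j\le\omega_j^n\le\pi^*\omega_{cX}^n$. The maximum is therefore at most $1$. Now let $c\to1$. ∎

From now on we identify $U_j$ with $U$ outside null sets. The logarithms of the local densities of $\Psi_j$ extend to plurisubharmonic functions on $U$, and
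$$dd^c\log\Psi_j\ge\omega_j\quad\text{as currents on }U.\tag{3.3}$$

Apply Lemma 5 to finitely many punctured coordinate polydiscs. It shows that all $\Psi_j$ are bounded by one volume form of Poincaré type on $U$, which is integrable. Since $\int\Psi_j\to\operatorname{vol}(L)>0$, the functions $\log\Psi_j$ do not tend locally uniformly to $-\infty$.

By compactness of plurisubharmonic functions, dominated convergence and Proposition 4(3), we may pass to a subsequence and find a measurable volume form $\Psi$, positive almost everywhere, such that
$$\log\Psi_j\to\log\Psi\ \text{ in }L^1_{\rm loc}(U),\qquad \omega_j^n\to\Psi\ \text{ in }L^1(U)\text{ and a.e.},\qquad\int_U\Psi=\operatorname{vol}(L).\tag{3.4}$$

## 4. The inequalities

Fix a non-unitary summand $\mathbb V$. Given a Hermitian metric on a tangent space of $U$, let $\theta_1,\dots,\theta_n$ be the values of $\theta$ on an orthonormal basis. Put
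$$e=\sum_k|\theta_k|^2=\operatorname{tr}_\omega\eta_{\mathbb V},\qquad M=\sum_k[\theta_k^*,\theta_k].$$
Call $\kappa>0$ *admissible* for $\mathbb V$ if $e^2\le\kappa|M|^2$ at every point and for every Hermitian metric.

**Lemma 6.** (a) *The number $\sigma(\mathbb V)$ is admissible.*

(b) *In the abelian case, let $m\le n$ be the generic rank of $v\mapsto\theta_v$. Then $\kappa=m\zeta/(m+1)$ is admissible. If $m=n$ and $e=|M|^2=\kappa$ at a point, then $\theta_v\theta_v^*\theta_v=\theta_v/(n+1)$ for all unit vectors $v$ at that point.*

*Proof.* (a) By (2.2), $e=\operatorname{tr}(HM)\le|H|\,|M|$.

(b) Choose the basis so that $\theta_k=0$ for $k>m$. The endomorphism $M$ equals $\sum\theta_k^*\theta_k$ on $E^{1,0}$ and $-\sum\theta_k\theta_k^*$ on $E^{0,1}$. Let $\mathbf E$ denote the mean over the unit sphere of $\mathbb C^m$. We have
$$\mathbf E(\bar v_iv_j\bar v_kv_l)=\frac{\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk}}{m(m+1)}.$$
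Since $\operatorname{rk}\theta_v\le\zeta$, two applications of Cauchy–Schwarz give
$$\frac{|M|^2}{m(m+1)}=\mathbf E\operatorname{tr}\big((\theta_v^*\theta_v)^2\big)\ge\frac1\zeta\,\mathbf E|\theta_v|^4\ge\frac1\zeta\Big(\frac em\Big)^2.$$
This proves admissibility.

Under the last hypothesis both inequalities are equalities. Then $|\theta_v|^2=\zeta/(n+1)$ for all unit $v$, and $\theta_v^*\theta_v$ has exactly $\zeta$ nonzero eigenvalues, all equal. They must equal $1/(n+1)$. ∎

For a Kähler metric $\omega$, the field $\theta$ is a holomorphic section of $\Omega^1\otimes\operatorname{End}E$. The mean curvatures of the two factors are $-\operatorname{Ric}\omega$ and $\operatorname{ad}M$. Also $-\sum_k\langle[M,\theta_k],\theta_k\rangle=|M|^2$. So the Bochner formula reads
$$\Delta e=|\nabla\theta|^2+\langle\operatorname{Ric}\omega,\eta_{\mathbb V}\rangle+|M|^2.\tag{4.1}$$

Write $e_j$ and $|\nabla\theta|_j$ for these quantities computed with $\omega_j$.

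**Proposition 7.** *Let $\kappa$ be admissible for $\mathbb V$.*

(a) *We have $n\deg\lambda(\mathbb V)\le\kappa\operatorname{vol}(L)$. If equality holds, then*
$$\int\left(\frac{|\nabla\theta|_j^2}{(e_j+\kappa)^2}+\frac{(e_j-\kappa)^2}{e_j+\kappa}\right)\omega_j^n\longrightarrow0.\tag{4.2}$$

(b) *In all cases, $\int_{\{e_j\ge2\kappa\}}\omega_j^n\to0$.*

*Proof.* Drop the index $j$. The function $e$ is bounded, since $\eta_{\mathbb V}$ is tame. From (4.1) and Cauchy–Schwarz,
$$\Delta e\ge|\nabla\theta|^2-(1+r)e+e^2/\kappa,\qquad|\partial e|^2\le e\,|\nabla\theta|^2.\tag{4.3}$$
Therefore
$$\Delta\log(e+\kappa)\ge\frac{\kappa|\nabla\theta|^2}{(e+\kappa)^2}+\frac{e(e-\kappa)}{\kappa(e+\kappa)}-r.$$
The middle term equals $\frac{e-\kappa}{2\kappa}+\frac{(e-\kappa)^2}{2\kappa(e+\kappa)}$. Lemma 2(b) now gives
$$\int\left(\frac{\kappa|\nabla\theta|^2}{(e+\kappa)^2}+\frac{(e-\kappa)^2}{2\kappa(e+\kappa)}\right)\omega^n\le\frac1{2\kappa}\int(\kappa-e)\,\omega^n+\int r\,\omega^n.$$
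By Lemma 2(a), $\int e_j\,\omega_j^n=n\,p_j^*\lambda(\mathbb V)\cdot A_j^{n-1}$. So the right side tends to $\big(\kappa\operatorname{vol}(L)-n\deg\lambda(\mathbb V)\big)/2\kappa$. This proves (a).

For (b), (4.3) gives $\Delta\log e\ge e/\kappa-1-r$ where $e>0$. Choose a smooth convex $\chi$ that is constant on $(-\infty,\log\kappa]$ and has $\chi'=1$ on $[\log2\kappa,\infty)$. Then $\chi(\log e)$ is smooth and bounded, and
$$\Delta\chi(\log e)\ge\mathbf 1_{\{e\ge2\kappa\}}-r.$$
Apply Lemma 2(b). ∎

## 5. The equality case

**Proposition 8.** *Let $\mathbb V_1,\dots,\mathbb V_k$ be non-unitary summands with admissible constants $\kappa_a$ such that $n\deg\lambda(\mathbb V_a)=\kappa_a\operatorname{vol}(L)$. Suppose that the Higgs field $\theta:T_U\to\operatorname{End}E$ of their external orthogonal direct sum $\mathbb V$ is generically injective. Then $S$ is locally symmetric and $\theta$ is parallel for $\omega_S$.*

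*Proof.* Put $\kappa=\sum\kappa_a$, $\eta=\sum\eta_{\mathbb V_a}$ and $e_j=\operatorname{tr}_{\omega_j}\eta$. Let $U^\circ\subset U$ be the connected Zariski open set where $\theta$ is injective. There $\eta$ is a Kähler metric. By (4.2) and (3.4), after passing to a subsequence, $e_j\to\kappa$ almost everywhere.

**Step 1: $\theta$ is parallel for $\eta$, and $\Psi$ is a constant multiple of $\eta^n$.**

On $U^\circ$, the map $\theta$ embeds $(T_U,\eta)$ holomorphically and isometrically in $\operatorname{End}E$. Let $\mathfrak a$ be its image and $\mathrm{II}$ its second fundamental form, which does not depend on $j$. The covariant derivative of $\theta$ for $\omega_j$ has the orthogonal decomposition
$$(\nabla_v\theta)(w)=\mathrm{II}(v,w)+\theta\big(\nabla^\eta_vw-\nabla^{\omega_j}_vw\big).\tag{5.1}$$
The trace of $\nabla^\eta-\nabla^{\omega_j}$ is $\partial\rho_j$, where $\rho_j=\log(\eta^n/\omega_j^n)$. By (3.4), $\rho_j$ converges almost everywhere to the finite limit $\rho=\log(\eta^n/\Psi)$.

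Fix $c>0$ and let $G_j=\{e_j\le3\kappa,\ |\rho_j|\le c\}$. On $G_j$, the eigenvalues of $\eta$ with respect to $\omega_j$ lie between $\exp(-c)(3\kappa)^{1-n}$ and $3\kappa$. So the two metrics are equivalent on $G_j$, uniformly in $j$. By (5.1), the second inequality in (4.3), and (4.2) for each $\mathbb V_a$,
$$\int_{G_j}\big(|\mathrm{II}|_\eta^2+|d\rho_j|_\eta^2+|de_j|_\eta^2\big)\eta^n\le C\int_{G_j}|\nabla\theta|_j^2\,\omega_j^n\longrightarrow0.\tag{5.2}$$
Almost every point with $|\rho|<c$ lies in $G_j$ for all large $j$. Since $c$ is arbitrary, Fatou's lemma gives $\mathrm{II}=0$ on $U^\circ$.

Now let $\chi\in C_c^\infty(\mathbb R)$. Choose $\chi_0\in C_c^\infty((0,3\kappa))$ with $\chi_0(\kappa)=1$, and put $F_j=\chi(\rho_j)\chi_0(e_j)$. This function vanishes near the exceptional locus of $p_j$, along which $\rho_j=-\infty$. So $F_j$ is a smooth function on $U^\circ$.

By (5.2), $dF_j\to0$ in $L^2$. Also $F_j\to\chi(\rho)$ boundedly and almost everywhere. Hence $\chi(\rho)$ has zero distributional derivative, and it is constant almost everywhere on $U^\circ$. This holds for every $\chi$, so $\rho$ is constant almost everywhere.

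**Step 2: the symmetric domain.** We use the classical construction from a Lie triple system.

Since $\mathrm{II}=0$, the subbundle $\mathfrak a$ is $\nabla$-parallel. So the curvature preserves it, which means $[[\mathfrak a^*,\mathfrak a],\mathfrak a]\subset\mathfrak a$. Also $[\mathfrak a,\mathfrak a]=0$, because $\theta\wedge\theta=0$. Hence
$$\mathfrak m=\mathfrak a\oplus[\mathfrak a,\mathfrak a^*]\oplus\mathfrak a^*$$
is a $\nabla$-parallel bundle of Lie algebras. It contains the values of $\theta$ and $\theta^*$, so it is preserved by the flat connection.

Its fibres are stable under $*$, hence reductive. Their centres are graded and $*$-stable. A central element of $\mathfrak a$ is normal and nilpotent, hence zero, and the degree zero part of $\mathfrak m$ lies in $[\mathfrak m,\mathfrak m]$. So the fibres are semisimple.

Let $Q$ be the flat Hermitian form polarizing $\mathbb V$, and let $\Phi$ be the period map of $\mathbb V$ on $\widetilde U$. Fix $x\in\widetilde U$ over $U^\circ$. Let $G\subset\mathrm U(Q)$ be the connected subgroup with Lie algebra $\mathfrak g=\mathfrak m_x\cap\mathfrak u(Q)$. It is semisimple and linear, hence closed.

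The degree zero part of $\mathfrak g$ and the space $\{a+a^*:a\in\mathfrak a_x\}$ form a Cartan decomposition. The group $\mathrm U(Q)$ acts properly on the period domain. So the orbit $X=G\cdot\Phi(x)$ is closed and is the symmetric space of $G$. Its tangent space at $\Phi(x)$ is the complex subspace $\mathfrak a_x$. Thus $X$ is a complex submanifold, isomorphic to a bounded symmetric domain of dimension $n$.

Near $x$, the elements $\theta_v+\theta_v^*$ lie in $\mathfrak g$, because $\mathfrak m$ is flat. So $d\Phi$ is tangent to the $G$-orbits, and $\Phi$ maps a neighbourhood of $x$ onto an open subset of $X$. By the identity theorem, $\Phi(\widetilde U)\subset X$ and the monodromy preserves $X$.

The form $\eta$ is the pullback of an invariant Kähler metric on $X$. Put $\xi=\Phi^*\omega_X$, a smooth form on $U$. On $U^\circ$, the metrics $\xi$ and $\eta$ have the same Levi-Civita connection and proportional volume forms. By Step 1 and (3.4),
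$$dd^c\log\Psi_j\longrightarrow dd^c\log\Psi=\xi\quad\text{weakly on }U^\circ.\tag{5.3}$$

**Step 3: two lower bounds for $\xi$.** We claim that
$$\Psi\le\xi^n\qquad\text{and}\qquad\eta_{\mathbb H}\le2\sigma(\mathbb H_{\mathbb C})\,\xi.\tag{5.4}$$

Work in a coordinate ball in $U^\circ$, with $\Psi_j=g_j\,\omega_{\rm euc}^n$ and $\Psi=g\,\omega_{\rm euc}^n$. Let $\alpha$ be a constant positive Hermitian matrix of determinant $1$. By (3.3) and the arithmetic–geometric mean inequality,
$$\operatorname{tr}_\alpha dd^c\log g_j\ge n(\det\omega_j)^{1/n}\ge n\,g_j^{1/n}.$$
In the limit, $\operatorname{tr}_\alpha\xi\ge n\,g^{1/n}$, and both sides are smooth. Minimizing over $\alpha$ at each point gives $\det\xi\ge g$. This is the first bound.

For the second, write $\sigma=\sigma(\mathbb H_{\mathbb C})$ and $N_j=\{\operatorname{tr}_{\omega_j}\eta_{\mathbb H}\ge2\sigma\}$. By Proposition 7(b) and (3.4), $\int_{N_j}\Psi\to0$. Since $\Psi>0$ almost everywhere, $\mathbf 1_{N_j}\to0$ in $L^1_{\rm loc}$. By (3.3),
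$$2\sigma\,dd^c\log\Psi_j\ge(1-\mathbf 1_{N_j})\,\eta_{\mathbb H}.$$
Now (5.3) gives the second bound on $U^\circ$, and continuity extends it to $U$.

**Step 4: uniformization.** Write $L\equiv P+R$ as in Lemma 3. By Lemma 2, (5.4) and (3.4),
$$P^n=\int_U\xi^n\ge\int_U\Psi=\operatorname{vol}(L).$$
Lemma 1 gives $R\cdot P^{n-1}=0$. If $n=1$, this says $R=0$.

If $n\ge2$, let $R_0$ be a component of $R$ meeting $U$. Since $P$ is nef, $R_0\cdot P^{n-1}=0$. Lemma 2 on a log resolution of $R_0$ gives $\int_{R_0\cap U}\xi^{n-1}=0$. By (5.4), $\eta_{\mathbb H}^{n-1}$ vanishes on $R_0\cap U$, so $\varphi$ has rank at most $n-2$ there.

As $\nu$ is finite, in either case the analytic set $\Sigma=b(U\cap\operatorname{Supp}R)$ has codimension at least two in $S$.

Since $\mathbb V$ comes from $S$, the map $\Phi$ induces $\Phi_S:\widetilde S\to X$. By (5.4), $\varphi$ is constant on each irreducible component of a fibre of $\Phi$. Hence $\Phi_S$ has discrete fibres and is locally finite.

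Outside $R$, the map $\Phi$ is locally biholomorphic. So over $S\setminus\Sigma$, the map $b$ is an isomorphism and $\Phi_S$ is locally biholomorphic. A finite map from a normal germ onto a smooth germ that is unramified in codimension one is an isomorphism, by purity of the branch locus. Therefore $S$ is smooth and $\Phi_S$ is locally biholomorphic everywhere.

The Kähler metric $\Phi_S^*\omega_X$ descends to $S$. By (5.4) it dominates a positive multiple of the pullback of a complete metric under the proper map $\nu$. So it is complete. A local isometry from a complete manifold is a covering, and $X$ is simply connected. Hence $\Phi_S$ is an isomorphism.

Finally, $\theta$ is parallel for $\omega_S$ on a dense open set by Steps 1 and 2, hence everywhere. ∎

## 6. Proofs of the theorems

**Lemma 9.** *Suppose $S$ is locally symmetric, and let $\mathbb V$ be a summand whose Higgs field is parallel for $\omega_S$. Compute $e$ and $M$ with $\omega_S$, and let $\Theta^S$ be the curvature of $T_S$. Then $e$ is constant, and*
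$$n\deg\lambda(\mathbb V)=e\operatorname{vol}(L),\qquad|M|^2=e,\qquad\big[[\theta_w^*,\theta_v],\theta_u\big]=\theta_{\Theta^S(v,\bar w)u}.$$

*Proof.* Apply Lemma 3 to $\xi=b^*\omega_S$, obtaining $L\equiv P+R$. Lemma 5, applied to $b\circ p_j:U_j\to S$, gives $\Psi_j\le\xi^n$. Hence $\operatorname{vol}(L)\le P^n$.

The function $e$ is constant because $\theta$ is parallel. Lemmas 1 and 2 give
$$n\deg\lambda(\mathbb V)=n\int\eta_{\mathbb V}\wedge\xi^{n-1}=e\int\xi^n=e\operatorname{vol}(L).$$
The second identity is (4.1) with $\operatorname{Ric}\omega_S=-\omega_S$. The third says that the parallel map $\theta$ intertwines the curvatures of $T_S$ and $\operatorname{End}E$. ∎

### Proof of Theorem C

If $\theta=0$, then $\eta_{\mathbb V}=0$, so $\deg\lambda(\mathbb V)=0$ by Lemma 2 and Proposition 4(1). Otherwise part (1) follows from Lemma 6(a) and Proposition 7. Part (2) is Proposition 8 with $\kappa_a=\sigma(\mathbb V_a)$.

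For part (3), take the trace over $v,w$ in the last identity of Lemma 9. This gives
$$[M,\theta_u]=-\theta_u=[H,\theta_u].$$
So $M-H$ is self-adjoint, is $\nabla$-parallel, preserves the Hodge decomposition, and commutes with $\theta$ and $\theta^*$. Its eigenspaces are therefore subvariations.

As $\mathbb V$ is irreducible, $M-H$ is a scalar. Its trace is zero, so $M=H$. Thus $e=|M|^2=\sigma(\mathbb V)$, and Lemma 9 gives the equality. ∎

### Proof of Theorem A

In the abelian case $\lambda(\mathbb V)=c_1(E^{1,0})$ and $\sigma(\mathbb V)=hh'/(h+h')$. Since $c_1(E)=0$,
$$\mu(E^{1,0})-\mu(E^{0,1})=\frac{\deg\lambda(\mathbb V)}{\sigma(\mathbb V)}.$$
So the inequality is Theorem C(1), and (A) is its equality case.

Let $\theta_{\mathbb H}$ be the Higgs field of $\mathbb H_{\mathbb C}$. We claim that
$$f\text{ is totally geodesic}\iff S\text{ is locally symmetric and }\theta_{\mathbb H}\text{ is parallel}.\tag{6.1}$$
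Indeed, $\nu^*T_{\mathcal A_g}=\operatorname{Sym}^2E^{0,1}$ is a parallel subbundle of $\operatorname{End}E$. The Siegel metric is a constant multiple of the Hodge metric, and $d\nu=\theta_{\mathbb H}$.

If $\theta_{\mathbb H}$ is parallel, it has constant rank and parallel image. So $\nu$ is a totally geodesic immersion.

Conversely, suppose $\nu$ is a totally geodesic immersion. It is proper, so the induced metric on $S$ is complete. Hence $\widetilde S$ maps isometrically onto a complete totally geodesic complex submanifold of Siegel space, which is a bounded symmetric domain. The map $d\nu$ is parallel for the induced metric, and therefore for $\omega_S$. This proves (6.1).

Now decompose $\mathbb H_{\mathbb C}$ orthogonally into irreducible summands. Since $\varphi$ is generically finite, the Higgs fields of the non-unitary ones have no common kernel at a general point. The theorem follows from (6.1) and parts (2) and (3) of Theorem C. ∎

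### Proof of Theorem B

For a unitary summand both sides of (B) vanish. For a non-unitary one, Lemma 6(b) and Proposition 7 give
$$n\deg E^{1,0}\le\frac{m\zeta}{m+1}\operatorname{vol}(L)\le\frac{n\zeta}{n+1}\operatorname{vol}(L),$$
which is (B).

In weight one, $\theta_v^2=0$. So whenever Lemma 9 applies, its last identity gives
$$\theta_{\Theta^S(v,\bar v)v}=-2\,\theta_v\theta_v^*\theta_v.\tag{6.2}$$

Suppose equality holds in (B) for a non-unitary summand. Then $m=n$, so Proposition 8 applies with $\kappa=n\zeta/(n+1)$. Thus $S$ is locally symmetric, and $\theta$ is parallel and injective on $T_S$.

Lemma 9 gives $e=|M|^2=\kappa$. By Lemma 6(b) and (6.2),
$$\Theta^S(v,\bar v)v=-\frac2{n+1}\,v\qquad\text{for all unit }v.\tag{6.3}$$
So $S$ has constant negative holomorphic sectional curvature and is a ball quotient.

**(2) ⇒ (1).** Apply the preceding argument to $\mathbb H_{\mathbb C}$ and use (6.1).

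**(1) ⇒ (3).** By (6.1), every summand has parallel Higgs field. On a ball quotient (6.3) holds. So by (6.2), for unit $v$ the nonzero eigenvalues of $\theta_v^*\theta_v$ all equal $1/(n+1)$.

Thus $|\theta_v|^2=\operatorname{rk}(\theta_v)/(n+1)$. By continuity the rank is constant on the unit sphere bundle, and hence equal to $\zeta$. So $e=n\zeta/(n+1)$, and Lemma 9 gives equality in (B).

For an irreducible non-unitary summand, Theorem A also gives (A). Comparing the two equalities yields $\zeta/(n+1)=\sigma/n$, which is (L).

**(3) ⇒ (2).** Together, (A) and (L) give equality in (B). Hence equality holds for each term of an orthogonal decomposition of $\mathbb H_{\mathbb C}$ into irreducible summands. Both sides of (B) are additive, since $\zeta$ is the rank of $\theta_v$ for general $v$. ∎
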